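\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\HH{\mathcal{H}}
\def\II{\mathcal{I}}
\def\OO{\mathcal{O}}
\def\fF{\mathfrak{F}}
\def\fM{\mathfrak{M}}
\def\fS{\mathfrak{S}}
\def\fW{\mathfrak{W}}
\def\kn{\mathrm{K}_{\mathrm{num}}}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pf}{Pf}
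\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Gorenstein curves on cubic fourfolds]{Gorenstein curves on cubic fourfolds, orthogonal objects, and irreducible symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Fano variety of lines and the singular O'Grady tenfold of a non-special cubic fourfold $Y$ are the first two members of an infinite series. The $m$-th member is a projective irreducible symplectic variety of dimension $m(m+3)$ and second Betti number $23$, parametrizing orthogonal objects in the Kuznetsov component of $Y$. For $m\geq3$ it is not birational to a hyperk\"ahler manifold, and it is not a locally trivial deformation of a moduli space of sheaves on a K3 surface. For odd $m$ it is birational to a component of the Hilbert scheme of smooth curves in $Y$. Hence infinitely many such components are birational to irreducible symplectic varieties. The first one after the lines is an $18$-dimensional family of elliptic sextics.
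\end{abstract}

\maketitle

\section{Introduction}

Curves on a smooth complex cubic fourfold $Y$ are a classical source of symplectic varieties. Beauville and Donagi \cite{BD} proved that the variety of lines $F(Y)$ is a hyperk\"ahler fourfold. Twisted cubics lead to a hyperk\"ahler eightfold \cite{LLSvS}. Li, Pertusi and Zhao \cite{LPZ} showed that elliptic quintics lead to a tenfold of O'Grady's type, birational to the twisted intermediate Jacobian fibration of $Y$ (see \cite{LSV,Vo}). In the last two cases the symplectic variety is the maximally rationally connected (MRC) quotient of the Hilbert scheme. All three constructions rely on the geometry of curves of small degree. In this paper we place the lines and the tenfold in a uniform construction that involves curves of arbitrarily large degree.

We work in the Kuznetsov component
\[
\Ku(Y)=\langle\OO_Y,\OO_Y(1),\OO_Y(2)\rangle^\perp\subset \mathrm D^{\mathrm b}(Y),
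\]
and we assume that $Y$ is \emph{non-special}: its primitive cohomology contains no non-zero Hodge class. This holds for very general $Y$. Each line $\ell\subset Y$ gives a stable object $P_\ell\in\Ku(Y)$ of class $v_0=\lambda_1+\lambda_2$. The moduli space $M(mv_0)$ of semistable objects of class $mv_0$ has dimension $2m^2+2$. It is $F(Y)$ for $m=1$, and it is the singular tenfold of \cite{LPZ} for $m=2$.

The duality
\[
\D(E)=\mathbf R\mathcal Hom(E,\OO_Y(-1))[1]
\]
induces an involution of $M(mv_0)$, which turns out to be trivial exactly when $m\leq2$. We continue the series by passing to its fixed locus. Let $W_m=W_m(Y)$ be the normalization of the component of the fixed locus obtained by deforming $P_{\ell_1}\oplus\dots\oplus P_{\ell_m}$ together with its self-duality (Definition \ref{def:W}). Then $W_1=F(Y)$ and $W_2=M(2v_0)$. Our first result is the following.

\begin{thm}[Propositions \ref{prop:sympl}, \ref{prop:sing}, \ref{prop:irr}, \ref{prop:H2}]\label{thm:A}
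Let $Y$ be a non-special cubic fourfold and let $m\geq2$.
\begin{enumerate}
\item $W_m$ is a projective irreducible symplectic variety of dimension $m(m+3)$.
\item There is an isomorphism of Hodge structures $H^2(W_m,\Q)\cong H^2(F(Y),\Q)$. In particular $W_m$ has second Betti number $23$ and Picard number one.
\item If $m\geq3$, then $W_m$ is not birational to a hyperk\"ahler manifold. Nor is it a locally trivial deformation of a moduli space of semistable sheaves on a K3 surface with generic polarization.
\end{enumerate}
\end{thm}

Here \emph{irreducible symplectic} has the strong meaning of \cite{GKP}: the singularities are symplectic, and on every quasi-\'etale cover the symplectic form generates the algebra of reflexive forms. By (2), the locally trivial deformations of $W_m$ with its polarization form a space of dimension $20$, and the varieties $W_m(Y)$ attain this number of moduli.

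The second result describes $W_m$ in terms of the projective geometry of $Y$.

\begin{thm}[Section \ref{sec:end}]\label{thm:B}
Let $Y$ be a non-special cubic fourfold.
\begin{enumerate}
\item If $m$ is odd, then $W_m$ is birational to an irreducible component of the Hilbert scheme of $Y$, taken with its reduced structure. Its general member is a smooth connected curve $C$, arithmetically Gorenstein in $\P^5$, with
\[
\deg C=\frac{m(m^2+7)}8,\qquad \omega_C\cong\OO_C(m-3).
\]
\item If $m$ is even, then $W_m$ is birational to an irreducible component of the moduli space of pairs $(X,G)$, where $X\in|\OO_Y(m/2)|$ is smooth and $G$ is an arithmetically Cohen--Macaulay bundle of rank $2$ on $X$ with determinant $\OO_X(m/2-1)$.
\end{enumerate}
\end{thm}

The first cases are listed below.
\begin{center}
\begin{tabular}{c|c|l}
$m$ & $\dim W_m$ & general point\\ \hline
$1$ & $4$ & a line \cite{BD}\\
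$2$ & $10$ & an instanton bundle on a hyperplane section \cite{LPZ}\\
$3$ & $18$ & an elliptic normal sextic\\
$4$ & $28$ & a rank $2$ bundle on a quadric section\\
$5$ & $40$ & a curve of degree $20$ and genus $21$
\end{tabular}
\end{center}

Together the two theorems give the following statement, which does not mention derived categories.

\begin{cor}
The Hilbert scheme of smooth curves on a non-special cubic fourfold has irreducible components of arbitrarily large dimension that are birational to irreducible symplectic varieties. They have Kodaira dimension zero, so each is its own MRC quotient.
\end{cor}

Both theorems are proved by studying $W_m$ near the sums $P_{\ell_1}\oplus\dots\oplus P_{\ell_m}$, where it is an orbifold. For irreducibility, the key point is that the gerbe of self-dualities of $P_\ell$ over $F(Y)$ is simply connected. For Theorem \ref{thm:B}, a first order deformation of the sum is an alternating $m\times m$ matrix of linear forms. For odd $m$, the curve $C$ is a smoothing of the union of the Pfaffian curve of this matrix with the $m$ lines.

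Several earlier works are close to ours. Two-forms on spaces of curves and sheaves on $Y$ were constructed by de Jong and Starr \cite{dJS}, where elliptic sextics appear in connection with rational sextics, and by Kuznetsov and Markushevich \cite{KM}. Sacc\`a \cite{Sa} proved that the ambient spaces $M(mv_0)$ are irreducible symplectic. The idea of taking the fixed locus of a duality comes from relative Prym varieties of K3 surfaces with an involution \cite{MT,ASF,BC+,Ca}. Those varieties carry Lagrangian fibrations, so they have Picard number at least two. We expect $W_m$ to deform to the Prym fibration over plane curves of degree $m$ attached to a double plane. We do not prove this, and we do not claim that the deformation types of the $W_m$ differ from these. Moduli of self-dual objects are studied in general in \cite{Bu}. The relation between alternating complexes and subcanonical subschemes is due to \cite{BE,EPW}, and \cite{Be2} treats Pfaffian hypersurfaces.

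We do not treat special cubic fourfolds, and we do not decide whether other components of the Hilbert scheme contain curves with the same invariants.

\medskip
\noindent\textbf{Plan of the paper.}
Section \ref{sec:prel} collects what we need on $\Ku(Y)$ and shows that $\D$ preserves stability. In Section \ref{sec:moduli} we construct $W_m$ and describe its local structure. In Section \ref{sec:irr} we prove irreducibility and compute the second cohomology. Section \ref{sec:curves} contains the proof of Theorem \ref{thm:B}.

\section{Preliminaries on stability and duality in $\Ku(Y)$}\label{sec:prel}

From now on $Y$ is a non-special cubic fourfold. We write $\OO=\OO_Y$ and $F=F(Y)$.

\subsection{Stability conditions and moduli spaces}
The Serre functor of $\Ku(Y)$ is the shift $[2]$ \cite{Ku}. Since $Y$ is non-special, the group $\kn(\Ku(Y))$ with the Mukai pairing $(\,,)=-\chi$ is the positive definite lattice $A_2$, with basis $\lambda_1,\lambda_2$ \cite{AT}. Let $\sigma$ be the stability condition of \cite{BLMS}. Its central charge is an isomorphism $A_2\otimes\R\to\C$, so $\sigma$ is generic for every class. We use the following results.

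\begin{enumerate}
\item[(M1)] The stack of semistable objects of a given non-zero class $v$ and a given phase is algebraic and has a proper good moduli space $M(v)$. If $v$ is primitive, then $M(v)$ is non-empty and consists of stable objects \cite{BLM+}.
\item[(M2)] For a line $\ell\subset Y$, let $P_\ell$ be the unique non-trivial extension
\begin{equation}\label{eq:P}
\OO(-1)[1]\to P_\ell\to\II_\ell .
\end{equation}
It is a stable object of $\Ku(Y)$ of class $v_0=\lambda_1+\lambda_2$, with $v_0^2=2$, and $\ell\mapsto P_\ell$ gives $F\cong M(v_0)$ \cite{LPZ1}.
\item[(M3)] For $m\geq2$, the space $M(mv_0)$ is a projective symplectic variety of dimension $2m^2+2$. Its stable locus is smooth, and its reflexive $2$-forms are the multiples of the symplectic form $\omega$. See \cite{LPZ} for $m=2$ and \cite{Sa} for $m\geq3$.
\end{enumerate}

\subsection{The duality}
Serre duality gives
\begin{equation}\label{eq:serre}
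H^k(Y,(\D E)(j))\cong H^{3-k}(Y,E(-2-j))^\vee .
\end{equation}
Hence $\D$ is an anti-autoequivalence of $\Ku(Y)$. The next lemma is an instance of the uniqueness of stability conditions on such categories (compare \cite{FP}). We include a proof.

\begin{lem}\label{lem:stab}
The functor $\D$ preserves $\sigma$-semistability and $\sigma$-stability, and it takes objects of equal phase to objects of equal phase.
\end{lem}

\begin{proof}
Let $Z$ be the central charge of $\sigma$. Let $\sigma'$ be the stability condition with central charge $Z'=\overline{Z\circ\D}$, whose semistable objects of phase $\phi$ are the duals of the $\sigma$-semistable objects of phase $-\phi$. We show that $\sigma$ and $\sigma'$ lie in the same $\widetilde{\mathrm{GL}}{}_2^+(\R)$-orbit.

By (M1) there are $\sigma$-stable objects $Q_k$, $k\in\Z$, of increasing phases, whose classes run through the six roots of $A_2$, with $Q_{k+3}=Q_k[1]$. Normalize $\sigma$ so that $Z(Q_k)=e^{i\pi k/3}$ and $Q_k$ has phase $k/3$. Since $\chi(Q_k,Q_{k+2})=1$, stability and Serre duality give $\Hom(Q_k,Q_{k+2})\neq0$.

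A $\sigma'$-semistable object $A$ has $\ext^1(A,A)=v(A)^2+2\hom(A,A)\geq4$, while $\ext^1(Q_k,Q_k)=4$. By Mukai's lemma \cite[Lemma 2.7]{HMS}, the sum of $\ext^1(A,A)$ over the Harder--Narasimhan factors $A$ of $Q_k$ is at most $4$. So $Q_k$ is $\sigma'$-semistable, and it is stable because its class is primitive. Let $\phi'_k$ be its phase. The differences $\phi'_{k+2}-\phi'_k$ lie in $(0,2)$, and $\phi'_{k+6}-\phi'_k=2$. We may normalize $\sigma'$ so that $Z'(Q_k)=e^{\pm i\pi k/3}$ and $\phi'_0=0$. The negative sign would make each of these differences equal to $4/3$, which is impossible. Hence $Z'=Z$ and $\phi'_k=k/3$.

Let $E$ be $\sigma$-semistable of phase $\phi$, and let $A\to E$ be its first $\sigma'$-Harder--Narasimhan factor, of phase $\psi$. Choose $k$ with $1/2<\psi-k/3\leq5/6$. Then $\chi(Q_k,A)>0$, so $\Hom(Q_k,A)\neq0$. The phases of $\mathrm{Cone}(A\to E)[-1]$ are smaller than $k/3$, so $\Hom(Q_k,E)\neq0$. Thus $k/3\leq\phi$ and $\psi\leq\phi+5/6$. Dually, the last factor has phase at least $\phi-5/6$. Two stability conditions with the same central charge at distance less than $1$ coincide \cite[Lemma 6.4]{Br}.
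\end{proof}

\subsection{Orthogonal objects}
Let $x=(x_1,x_2,x_3)$ be local equations of a line $\ell$. Locally $P_\ell$ is the middle part $\OO^3\to\OO^3$ of the Koszul complex, placed in degrees $-1$ and $0$, with differential
\[
K(x)=\begin{pmatrix}0&x_3&-x_2\\-x_3&0&x_1\\x_2&-x_1&0\end{pmatrix}.
\]
It follows that $\D P_\ell$ is again a non-trivial extension \eqref{eq:P}, so $\D P_\ell\cong P_\ell$. This isomorphism is unique up to a scalar. We fix the sign of the natural isomorphism $\mathrm{id}\cong\D^2$ so that it is symmetric.

\begin{defn}
An \emph{orthogonal object} is a pair $(E,\varphi)$, with $E\in\Ku(Y)$ and $\varphi\colon E\to\D E$ a symmetric isomorphism.
\end{defn}

\begin{lem}\label{lem:alt}
Let $(E_t,\varphi_t)$ be a family of orthogonal objects over a disc, with $E_0$ of Tor-amplitude $[-1,0]$. Trivialize $\OO(1)$ near a point $y\in Y$. Near $y$, the object $E_0$ is represented by a two-term complex with alternating differential, in such a way that $\varphi_0$ is the identity. Every such presentation extends to one of $(E_t,\varphi_t)$ near $(y,0)$.
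\end{lem}

\begin{proof}
Represent $E_0$ by a minimal complex $K\to L$ of free modules over $\OO_{Y,y}$. Then $\varphi_0$ is an isomorphism of complexes. After averaging it with its transpose, we may assume that it is strictly symmetric. It identifies $L$ with $K^\vee$, and the differential becomes symmetric or alternating, according to a universal sign.

To determine the sign, take $E_0=P_\ell$ and $y\in\ell$. In the symmetric case there would be $g\in\mathrm{GL}_3(\C)$ with $gK(x)$ symmetric for all $x\in\C^3$. Comparing left and right kernels, every $x$ would be an eigenvector of $g^{\mathsf T}$. Then $g$ would be a scalar, which is absurd.

For the last claim, lift the complex, represent $\varphi_t$ by a chain map that is the identity at $t=0$, and average again.
\end{proof}

Let $\fF\to F$ be the $\mu_2$-gerbe parametrizing the orthogonal objects $(P_\ell,\varphi)$.

\begin{lem}\label{lem:gerbe}
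The stack $\fF$ is simply connected.
\end{lem}

\begin{proof}
Let $h$ be the Pl\"ucker class and $\mathbb L\subset Y\times F$ the universal line. The determinant of the normal bundle of $\mathbb L$ is the restriction of $\OO(1)\boxtimes\OO_F(h)$. Hence the $P_\ell$ form a family $\mathcal P$ with $\HH^0(\mathcal P)=\II_{\mathbb L}$ and $\HH^{-1}(\mathcal P)=\OO(-1)\boxtimes\OO_F(-h)$. Comparing the sheaves $\HH^0$ gives $\D\mathcal P\cong\mathcal P\otimes\OO_F(h)$. So $\fF$ is the gerbe of square roots of $\OO_F(h)$.

The variety $F$ is simply connected, and $h$ is primitive because its Beauville--Bogomolov square is $6$. In the exact sequence $\pi_2(F)\to\mu_2\to\pi_1(\fF)\to1$, the first map is evaluation of $h$ modulo $2$. It is therefore surjective.
\end{proof}

\section{The moduli space of orthogonal objects}\label{sec:moduli}

In this section we construct $W_m$ and prove Theorem \ref{thm:A}(3). Fix $m\geq2$. Let $\fM$ be the stack of semistable objects of class $mv_0$ with the same phase as the $P_\ell$, and put $M=M(mv_0)$. By Lemma \ref{lem:stab}, the duality defines an action of $\Z/2$ on $\fM$ and an involution $\D$ of $M$. The fixed point stack $\fW$ of this action is the algebraic stack of semistable orthogonal objects; see \cite{Ro} for fixed points and quotients of stacks.

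The fixed locus of $\D$ in the stable locus $M^s$ is smooth. A self-duality of a stable object is either symmetric or antisymmetric, and the type is locally constant in families. So the stable part of $\fW$ is a $\mu_2$-gerbe over a union of connected components of this fixed locus.

\subsection{Local structure}
Let $\ell_1,\dots,\ell_m$ be distinct lines and put $P_i=P_{\ell_i}$. Let $(E_0,\varphi_0)$ be the sum of orthogonal objects $(P_i,\varphi_i)$. Taking adjoints is a graded anti-involution $f\mapsto f^*$ of the algebra $\Ext^\bullet(E_0,E_0)$. The duality acts on infinitesimal automorphisms, deformations and obstructions by $\theta(f)=-f^*$.

For $i\neq j$, the only non-zero group $\Ext^k(P_i,P_j)$ is $\Ext^1$, which has dimension $v_0^2=2$. The involution $\theta$ exchanges it with $\Ext^1(P_j,P_i)$. On $T_i:=\Ext^1(P_i,P_i)=T_{\ell_i}F$ we have $\theta=1$, because $\D$ acts trivially on $F$. The Yoneda product on $T_i$ is alternating and non-degenerate, and for $a,b\in T_i$ we get
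\[
(ab)^*=-b^*a^*=-ba=ab .
\]
Thus $\theta=-1$ on $\Ext^2(E_0,E_0)$. The invariant part of $V=\Ext^1(E_0,E_0)$ is
\begin{equation}\label{eq:V}
V^+=\bigoplus_iT_i\ \oplus\ \bigoplus_{i<j}N_{ij},\qquad N_{ij}\cong\Ext^1(P_i,P_j).
\end{equation}
It has dimension $4m+m(m-1)=m(m+3)$. The group $\Aut(E_0,\varphi_0)=\mu_2^m$ acts trivially on $T_i$, and on $N_{ij}$ by the product $\chi_i\chi_j$ of the $i$-th and $j$-th characters. We set $N_{ji}=N_{ij}$. The \emph{graph} of $e\in V^+$ has vertices $1,\dots,m$, and an edge $ij$ whenever the component of $e$ in $N_{ij}$ is non-zero.

\begin{lem}\label{lem:local}
Analytically near $(E_0,\varphi_0)$, the stack $\fW$ is isomorphic to $[V^+/\mu_2^m]$ near $0$. The object corresponding to $e\in V^+$ is stable if and only if the graph of $e$ is connected. The induced map $V^+/\mu_2^m\to M$ is injective near $0$.
\end{lem}

\begin{proof}
The stabilizer of $E_0$ in $[\fM/(\Z/2)]$ is $G=T\rtimes\langle\tau\rangle$, where $T=\Aut(E_0)=(\C^*)^m$. The involution $\tau$ is given by $\varphi_0$ and acts on $T$ by inversion. Apply the slice theorem \cite{AHR} to this quotient stack. It gives an affine $G$-scheme $R$ with a fixed point $0$, and an \'etale map $[R/T]\to\fM$ that is compatible with the involutions and is pulled back from an \'etale map of good moduli spaces. Near $0$ we may embed $R$ equivariantly in its tangent space $V$.

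As in \cite[Lemma 3.2]{LPZ}, the completion of $R$ at $0$ is the zero locus of a $G$-equivariant formal Kuranishi map $\kappa\colon V\to\Ext^2(E_0,E_0)$. Since $\tau$ acts on the target by $-1$, the map $\kappa$ vanishes on $V^+$. So $R^\tau=V^+$ near $0$. All elements of the coset $T\tau$ are $T$-conjugate to $\tau$, and $T^\tau=\mu_2^m$. Hence the fixed point stack of $[R/T]$ is $[R^\tau/\mu_2^m]$.

The torus $T$ acts on $\Ext^1(P_i,P_j)$ by $t_j/t_i$. The weights that occur in $e\in V^+$ come in opposite pairs, so the orbit $Te$ is closed and the corresponding object is polystable. It is stable exactly when its stabilizer consists of scalars, that is, when the graph is connected. Finally, if $e$ and $te$ both lie in $V^+$, then $t_j/t_i=\pm1$ along every edge. So $te\in\mu_2^m\cdot e$.
\end{proof}

Let $U\subset F^m$ be the open set of $m$-tuples of distinct lines, and let $\fS\subset\fF^m$ be its preimage. Direct sum defines a morphism $\fS\to\fW$. Its image is connected and, by Lemma \ref{lem:local}, lies in the smooth locus of $\fW$. It is therefore contained in a unique irreducible component $\fW_m$.

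\begin{defn}\label{def:W}
The variety $W_m$ is the normalization of the closure of the image of $\fW_m$ in $M$. We put $W_1=F$.
\end{defn}

An injective holomorphic map between normal spaces of the same pure dimension is an open embedding. So Lemma \ref{lem:local} identifies an open subset of $W_m$ with a neighbourhood of $0$ in $V^+/\mu_2^m$.

\subsection{The symplectic form and the singularities}

\begin{prop}\label{prop:sympl}
The variety $W_m$ is a projective symplectic variety of dimension $m(m+3)$, and $W_2=M(2v_0)$.
\end{prop}

\begin{proof}
The variety $W_m$ is finite over $M$, and its dimension is given by \eqref{eq:V}. Its image has codimension $(m-1)(m-2)$ in $M$. This settles the case $m=2$.

Let $m\geq3$. By (M3) we have $\D^*\omega=\pm\omega$. With the negative sign, the fixed locus in $M^s$ would be Lagrangian, of dimension $m^2+1\neq m(m+3)$. So $\D$ is symplectic, and $M/\langle\D\rangle$ is a symplectic variety \cite[Proposition 2.4]{Be1}. The singular locus of $M^s/\langle\D\rangle$ is the image of the fixed locus. Hence $W_m$ is the normalization of an irreducible component of the singular locus of $M/\langle\D\rangle$. Such a normalization is a symplectic variety by Kaledin's theorem \cite[Theorem 2.3]{Ka}.
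\end{proof}

\begin{prop}\label{prop:sing}
For $m\geq3$, the variety $W_m$ satisfies Theorem \ref{thm:A}(3).
\end{prop}

\begin{proof}
Take $e\in V^+$ whose graph has the two components $\{1\}$ and $\{2,\dots,m\}$. At the corresponding point, $W_m$ is locally the product of a manifold with $\C^{2m-2}/\pm1$. This germ is terminal and analytically $\Q$-factorial. A $\Q$-factorial terminalization of $W_m$ is thus an isomorphism over it, and so it is a singular minimal model of $W_m$. But every minimal model of a projective hyperk\"ahler manifold is smooth, by results of Kawamata and Namikawa; see \cite[Section 6]{GLR}.

Now consider a moduli space of sheaves on a K3 surface with generic polarization. Its transversal singularity along a component of the singular locus is either a surface singularity, or the cone of traceless $N\times N$ matrices of rank at most one with $N\geq3$ (see \cite{KLS}). The smooth locus of this cone is simply connected. Neither singularity is $\C^{2m-2}/\pm1$.
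\end{proof}

\section{Irreducibility and second cohomology}\label{sec:irr}

We now complete the proof of Theorem \ref{thm:A}. We keep $m\geq2$, and we write $\omega$ also for the symplectic form of $W_m$.

\begin{prop}\label{prop:irr}
The variety $W_m$ is irreducible symplectic.
\end{prop}

\begin{proof}
By the decomposition theorem \cite{HP}, there is a quasi-\'etale cover
\[
X=X_1\times\dots\times X_r\to W_m
\]
whose factors have positive dimension and are irreducible symplectic, except for at most one abelian factor. Calabi--Yau factors of dimension at least $3$ do not occur, because $X$ is symplectic. It suffices to show that $r=1$ and that $X$ is not abelian. Indeed, every quasi-\'etale cover of $W_m$ is dominated by one of $X$.

\textbf{Step 1: lifting $\fS$ to the cover.}
By Lemma \ref{lem:local}, the image of $\fS$ has a smooth Deligne--Mumford open neighbourhood $\fW^\circ\subset\fW_m$ in which the strictly semistable objects have codimension at least $2$. The stable part of $\fW^\circ$ is a gerbe over an open subset of the smooth locus of $W_m$. The pullback of $X$ to it is a finite \'etale cover, which extends by purity to a finite \'etale cover $\fW'\to\fW^\circ$.

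The projector onto the tangent bundle of $X_1$ extends to an idempotent endomorphism $p$ of $T_{\fW'}$. Its kernel and image are integrable subbundles. The form $\omega$ extends to a symplectic form on $\fW'$. At most one factor of $X$ carries $1$-forms, so $\omega$ is a sum of forms on the factors. Hence $p$ is self-adjoint for $\omega$.

The complement of $\fS$ in $\fF^m$ has codimension $4$. By Lemma \ref{lem:gerbe}, the stack $\fS$ is simply connected. So $\fS\to\fW^\circ$ lifts to a morphism $\fS\to\fW'$.

\textbf{Step 2: $p$ is diagonal along $\fS$.}
By \eqref{eq:V}, the pullback of $T_{\fW'}$ to $\fS$ is
\[
T_U\oplus\bigoplus_{i<j}N_{ij},\qquad T_U=\bigoplus_iT_i .
\]
The summands $T_U$ and $N_{ij}$ are the eigenbundles of the inertia group $\mu_2^m$. They are therefore preserved by $p$ and mutually orthogonal for $\omega$. A self-adjoint endomorphism of a symplectic plane is a scalar, so $p$ is $0$ or $1$ on each $N_{ij}$.

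On $T_U$, the forms $\omega$ and $\omega(p\,\cdot,\cdot)$ are holomorphic $2$-forms on $U$, and they extend to $F^m$. Both are linear combinations of the symplectic forms of the $m$ factors, and the first is non-degenerate. Hence $p$ is also $0$ or $1$ on each $T_i$.

\textbf{Step 3: $p$ takes the same value on $T_i$ and $N_{ij}$.}
Suppose it does not. After possibly replacing $p$ by $1-p$, we have $T_i\subset\ker p$ and $N_{ij}\subset\im p$. Fix all the orthogonal objects $(P_k,\varphi_k)$ with $k\neq i$, and let the $i$-th one vary. This gives a morphism $\fF^\circ\to\fW'$, where $\fF^\circ$ is $\fF$ with finitely many points removed.

This morphism is tangent to the foliation $\ker p$. So Bott's connection is a flat connection on the pullback of the normal bundle $T_{\fW'}/\ker p\cong\im p$. Since $\fF^\circ$ is simply connected, this pullback is a trivial bundle, and the inertia group $\mu_2$ of $\fF^\circ$ acts trivially on it. But $\mu_2$ acts by $-1$ on its subbundle $N_{ij}$, a contradiction.

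It follows that $p$ is a scalar along $\fS$. Its rank is $\dim X_1>0$, so $X=X_1$. If $X$ were abelian, then $T_{\fW'}$ would be trivial, which is again excluded by the action of inertia on $N_{12}$.
\end{proof}

The next argument is the usual one for singular symplectic varieties: a stratum persists under locally trivial deformations, and this bounds $H^2$.

\begin{prop}\label{prop:H2}
There is a finite morphism $\nu\colon\Sym^mF\to W_m$ such that
\[
\nu^*\colon H^2(W_m,\Q)\to H^2(\Sym^mF,\Q)\cong H^2(F,\Q)
\]
is an isomorphism.
\end{prop}

\begin{proof}
Direct sum is an injective finite morphism $\Sym^mF\to M$. By construction it lifts to $W_m$ over the image of $U$. The lift extends to a morphism $\nu$, because $\Sym^mF$ is normal and $W_m\to M$ is finite. Thus $\nu$ is the normalization of its image. In the chart $V^+/\mu_2^m$, this image is $\bigoplus_iT_i$, the locus with the largest stabilizer. So it is the closure of a stratum of the stratification of $W_m$ by iterated singular loci.

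Consequently $\nu$ deforms along every small locally trivial deformation $W'$ of $W_m$, and $\ker\nu^*$ remains a Hodge substructure of $H^2(W',\Q)$. By the local Torelli theorem \cite[Section 5]{BL}, a very general $W'$ has no non-zero rational $(1,1)$-class. Since $h^{2,0}(W')=1$, either a given Hodge substructure or its orthogonal complement has type $(1,1)$. So $H^2(W',\Q)$ is irreducible. An ample class does not lie in $\ker\nu^*$, hence $\nu^*$ is injective.

The image of $\nu^*$ contains an ample class and has a non-zero $(2,0)$-part. As $Y$ is non-special, $H^2(F,\Q)$ is the sum of $\Q h$ and an irreducible Hodge structure \cite{BD}. Hence $\nu^*$ is surjective.
\end{proof}

\section{Application: Gorenstein curves and Pfaffian sections}\label{sec:curves}

In this section we prove Theorem \ref{thm:B}. The case $m=1$ is clear, so let $m\geq2$. Put $c=1$ if $m$ is even and $c=3$ if $m$ is odd.

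For an alternating matrix $A$ of functions, let $Z(A)$ be the scheme defined by its Pfaffian if its size is even, and by its submaximal Pfaffians if its size is odd. This scheme is unchanged by congruence and by adding an invertible block. By Lemma \ref{lem:alt} we obtain a subscheme $Z(E)\subset Y$ for every orthogonal object $E$ of Tor-amplitude $[-1,0]$. The main task is to show that $Z(E)$ is smooth of codimension $c$ for general $E\in W_m$.

\subsection{First order deformations}

\begin{lem}\label{lem:ext}
Let $\ell,\ell'\subset Y$ be disjoint lines. Sending $e\colon P_\ell\to P_{\ell'}[1]$ to the induced map $\HH^{-1}(P_\ell)\to\HH^0(P_{\ell'})$ gives an isomorphism
\[
\Ext^1(P_\ell,P_{\ell'})\cong H^0(\II_{\ell\cup\ell'}(1)).
\]
\end{lem}

\begin{proof}
Since $\Hom(P_\ell,P_{\ell'})=0$, the triangle \eqref{eq:P} gives an exact sequence
\[
0\to\Hom(\OO(-1)[1],P_{\ell'})\to\Ext^1(\II_\ell,P_{\ell'})\to\Ext^1(P_\ell,P_{\ell'})\to H^0(\II_{\ell'}(1)).
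\]
The first term is $\C$. As $H^\bullet(P_{\ell'})=0$ and the lines are disjoint, the second is
\[
\Ext^2(\OO_\ell,P_{\ell'})=\Ext^3(\OO_\ell,\OO(-1))=\C .
\]
So the last map is injective. Locally $\HH^{-1}(P_\ell)=\ker K(x)$ is generated by the vector $x$. Hence the linear forms in the image also vanish on $\ell$. Both sides of the claimed isomorphism have dimension $2$.
\end{proof}

Now let $\ell_1,\dots,\ell_m$ be general lines, and put $S_{ij}=Y\cap\langle\ell_i,\ell_j\rangle$. Every smooth cubic surface contains two disjoint lines, so $\langle\ell_i,\ell_j\rangle$ is a general $\P^3$. The lines of $Y$ that meet a given smooth cubic surface form a family of dimension at most $3$. It follows that, for distinct indices:
\begin{itemize}
\item $S_{ij}$ is a smooth cubic surface;
\item $\ell_k\cap S_{ij}=\emptyset$, and so $S_{ij}\cap S_{ik}=\ell_i$;
\item $S_{ij}\cap S_{kl}$ is finite, since a general $\P^3$ contains none of the $27$ lines of $S_{ij}$.
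\end{itemize}

Let $\cA$ be the space of alternating $m\times m$ matrices $A$ with $A_{ij}\in H^0(\II_{\ell_i\cup\ell_j}(1))$. A class $e\in V^+$ induces a map
\[
A(e)\colon\OO(-1)^m=\HH^{-1}(E_0)\to\HH^0(E_0)\subset\OO^m .
\]
It is alternating by Lemma \ref{lem:alt}. By Lemma \ref{lem:ext}, the map $e\mapsto A(e)$ is a surjection $V^+\to\cA$.

For $A\in\cA$, let $A^{(i)}$ be the matrix obtained by deleting the $i$-th row and column. The $i$-th row of $A$ vanishes on $\ell_i$. Its differential at $y\in\ell_i$ is a linear map $b_y\colon\C^{m-1}\to N^\vee_{\ell_i/Y,y}$.

\begin{lem}\label{lem:general}
A general $A\in\cA$ has the following properties.
\begin{enumerate}
\item[(a)] On $Y^\circ=Y\setminus\bigcup_i\ell_i$, the scheme $Z(A)$ is smooth of codimension $c$.
\item[(b)] If $m$ is even, $A^{(i)}$ has corank $1$ everywhere on $\ell_i$. If $m$ is odd, $\Pf A^{(i)}$ has only simple zeros on $\ell_i$.
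\item[(c)] For all $y\in\ell_i$, the map $b_y$ is injective on $\ker A^{(i)}(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For $m=2$, the scheme $Z(A)$ is a general hyperplane section through the smooth surface $S_{12}$, so it is smooth. For $m=3$, choose general points $y_i\in\ell_i$, and let $A_{ij}$ be the equation of $\langle\ell_i,\ell_j,y_k\rangle$. Then $Z(A)$ is the section of $Y$ by the general plane $\langle y_1,y_2,y_3\rangle$, so it is smooth.

Let $m\geq4$. In the space of alternating forms on $\C^m$, let $\Sigma$ be the Pfaffian locus of codimension $c$. Its singular locus has codimension at least $6$. Its conormal space at a smooth point $B$ is $\bigwedge^2\ker B$. For $y\in Y^\circ$, the evaluation $A\mapsto A(y)$ maps $\cA$ onto the space of matrices whose $ij$ entry vanishes whenever $y\in S_{ij}$. Call $A$ \emph{bad at $y$} if $A(y)$ is a singular point of $\Sigma$, or a smooth point at which this space is not transverse to $\Sigma$.

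If $y$ lies on no $S_{ij}$, the bad matrices have codimension at least $6>\dim Y$. Suppose that $y$ lies on exactly one $S_{ij}$. Transversality fails only if the $i$-th and $j$-th rows of $A(y)$ vanish, which imposes $2(m-2)\geq4$ conditions. Lying in the singular locus of $\Sigma$ imposes at least $5$. Both numbers exceed $\dim S_{ij}$. There remain finitely many points $y$. For each of them, the pairs $ij$ with $y\in S_{ij}$ are mutually disjoint. As $m\geq4$, we can choose $\lfloor m/2\rfloor$ disjoint pairs different from these. So $A(y)\notin\Sigma$ for general $A$.

Thus a general $A$ is bad at no point of $Y^\circ$. Away from the bad pairs, the incidence scheme $\{(y,A):A(y)\in\Sigma\}$ is smooth of codimension $c$. Now (a) follows by generic smoothness.

(b) The line $\ell_i$ is disjoint from $S_{jk}$ for $j,k\neq i$. So the evaluation $A\mapsto A^{(i)}(y)$ is surjective for all $y\in\ell_i$, and Bertini's theorem applies.

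(c) The $i$-th row can be chosen independently of $A^{(i)}$. Since $S_{ij}$ is smooth at $y$, the $j$-th column of $b_y$ ranges over a $2$-dimensional space, and the columns vary independently. So $b_y$ can be made injective on any given subspace of dimension $2$. This settles the case of odd $m$, where only finitely many points $y$ matter. If $m$ is even, the vanishing of $b_y$ on the line $\ker A^{(i)}(y)$ imposes at least two conditions. So a general $A$ avoids it along all of $\ell_i$.
\end{proof}

\subsection{Smoothing the degeneracy locus}

\begin{prop}\label{prop:smooth}
Let $(E_t,\varphi_t)$ be a deformation of $(E_0,\varphi_0)$ over a disc, whose tangent vector $e\in V^+$ is general. For small $t\neq0$, the object $E_t$ is stable, and $Z(E_t)$ is non-empty and smooth of codimension $c$.
\end{prop}

\begin{proof}
Such deformations exist, and $E_t$ is stable, by Lemma \ref{lem:local}. The matrix $A=A(e)$ satisfies Lemma \ref{lem:general}. Since $Y$ is compact, it suffices to work near each point $(y,0)$. We use the presentations of Lemma \ref{lem:alt}.

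If $y\in Y^\circ$, then $E_0$ is presented by the zero $m\times m$ matrix, and $E_t$ by $t(A+O(t))$. Near a point of $Z(A)$, after removing an invertible block, $A$ has size $2$ or $3$ and its $c$ entries have independent differentials. This persists for $A+O(t)$.

Let $y\in\ell_i$. Then $E_0$ is presented by $K(x)\oplus0_{m-1}$, and $E_t$ by
\[
\begin{pmatrix}K(x)+O(t)&t\,(b+O(t))\\-t\,(b+O(t))^{\mathsf T}&t\,(A^{(i)}+O(t))\end{pmatrix}.
\]
Up to a unit, $x^{\mathsf T}b$ is the $i$-th row of $A$. So we may identify $b(y)$ with $b_y$. Let $r$ be the corank of $A^{(i)}(y)$. For $t\neq0$ we split off an invertible block of size $m-1-r$ from the lower right corner. Its inverse is $O(t^{-1})$, and all other entries in its rows and columns are $O(t)$. Hence the remaining matrix has the form
\[
B=\begin{pmatrix}K(\tilde x)&t\,\tilde b\\-t\,\tilde b^{\mathsf T}&t\,\tilde a\end{pmatrix},
\]
with $\tilde x,\tilde b,\tilde a$ holomorphic near $(y,0)$. Here $\tilde x=x+O(t)$, and $\tilde a$ is an alternating $r\times r$ matrix that vanishes at $(y,0)$. The $3\times r$ matrix $\tilde b(y,0)$ is the restriction of $b_y$ to $\ker A^{(i)}(y)$, so it has rank $r$. By Lemma \ref{lem:general}(b) there are three cases.

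If $r=0$, then $Z(B)=\{\tilde x=0\}$ is a smooth curve. If $r=1$, then $\Pf B=\pm t\,\tilde x^{\mathsf T}\tilde b$ defines a smooth divisor.

If $r=2$, let $s$ be the upper entry of $\tilde a$. At $t=0$ it equals $\Pf A^{(i)}$ up to a unit, so it has a simple zero on $\ell_i$. Thus $(\tilde x_1,\tilde x_2,\tilde x_3,s)$ are local coordinates on $Y$ for each small $t$. After a congruence in the first three indices, we may assume that the columns of $\tilde b$ are the first two basis vectors. Up to sign, the five submaximal Pfaffians of $B$ are then
\[
t\tilde x_1,\quad t\tilde x_2,\quad t(s\tilde x_3-t),\quad ts\tilde x_1,\quad ts\tilde x_2 .
\]
For $t\neq0$ they define the smooth curve $\tilde x_1=\tilde x_2=0$, $s\tilde x_3=t$.
\end{proof}

For example, when $m=3$ the curve $Z(E_t)$ is a smoothing of a plane cubic with three lines attached.

\subsection{Proof of Theorem \ref{thm:B}}\label{sec:end}
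By \eqref{eq:P} we have $H^1(P_\ell(j))=0$ for all $j$. By semicontinuity, we may choose $t$ in Proposition \ref{prop:smooth} so that $E=E_t$ satisfies
\begin{equation}\label{eq:H1}
H^1(E(j))=0\quad\text{for all }j\in\Z .
\end{equation}
Let $W^\circ\subset W_m$ be the open set of stable objects of Tor-amplitude $[-1,0]$ whose degeneracy locus is smooth of codimension $c$. It contains $E$.

\medskip
\noindent\textbf{Odd case.}
Write $m=2a+1$ and $C=Z(E)$. The submaximal Pfaffians of a minimal alternating presentation generate $\II_C$ minimally \cite{BE}. So near $C$ the complex $E$ is given by $K(x)$, where $x$ are local equations of $C$. Away from $C$ the differential has corank one. Since $\mathrm{Pic}\,Y=\Z$ and $E$ is self-dual, its cohomology sheaves are $\HH^0(E)=\II_C(a')$ and $\HH^{-1}(E)=\OO(-a'-1)$ for some $a'$. Comparing first Chern classes in $\ch(E)=m\ch(P_\ell)$ gives $a'=a$. We obtain a triangle
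\begin{equation}\label{eq:EC}
\OO(-a-1)[1]\to E\to\II_C(a).
\end{equation}
Comparing third Chern characters gives
\[
\deg C=\frac{a^3+(a+1)^3+m}2=\frac{m(m^2+7)}8 .
\]
The class of \eqref{eq:EC} lies in
\[
\Ext^2(\II_C,\OO(-m))\cong H^0(C,\omega_C(3-m)),
\]
and by the local description it vanishes nowhere. Hence $\omega_C\cong\OO_C(m-3)$. By \eqref{eq:H1} and \eqref{eq:EC}, we have $H^1(\II_C(j))=0$ for all $j$. So $C$ is connected and arithmetically Cohen--Macaulay in $\P^5$. Being subcanonical, it is arithmetically Gorenstein.

The assignment $E\mapsto Z(E)$ is a morphism from $W^\circ$ to the Hilbert scheme of $Y$. The curves in its image are connected, so the extension group above has dimension one and each curve determines its object. Thus the morphism is injective.

It remains to see that the image contains a neighbourhood of $[C]$. For $C'$ near $C$ we have $H^1(\II_{C'}(m-3))=0$, so
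\[
h^0(\OO_{C'}(m-3))+h^0(\II_{C'}(m-3))=h^0(\OO(m-3)).
\]
Both summands are upper semicontinuous, hence both are locally constant. So $h^1(\OO_{C'}(m-3))=1$, and the degree zero line bundle $\omega_{C'}(3-m)$ is trivial. Over a reduced neighbourhood of $[C]$, the non-trivial extensions \eqref{eq:EC} therefore form a family $E_{C'}$ deforming $E$. Each $E_{C'}$ is locally given by a Koszul matrix, so it is self-dual, just as $P_\ell$ is. Lying in $\Ku(Y)$ and being stable are open conditions. Hence $E_{C'}$ is a point of the fixed locus of $\D$ in $M^s$ close to $E$. This fixed locus is smooth, so $E_{C'}\in W^\circ$, and $Z(E_{C'})=C'$. This proves (1).

\medskip
\noindent\textbf{Even case.}
The divisor $X=Z(E)$ is smooth, so the minimal presentations of $E$ along $X$ have size $2$. Hence $E=\iota_*G$, where $\iota\colon X\to Y$ is the inclusion and $G$ is a vector bundle of rank $2$. The first Chern class of $E$ gives $X\in|\OO(m/2)|$. We have
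\[
\D(\iota_*G)\cong\iota_*\bigl(G^\vee(m/2-1)\bigr),
\]
and $\mathrm{Pic}\,X=\Z$ by the Lefschetz theorem. So $\det G\cong\OO_X(m/2-1)$. By \eqref{eq:H1} and \eqref{eq:serre}, the bundle $G$ has no intermediate cohomology.

Conversely, let $(X',G')$ be a small deformation of $(X,G)$. Then $\det G'\cong\OO_{X'}(m/2-1)$, so $\iota_*G'$ is self-dual. As in the odd case it is a point of $W^\circ$, and it determines the pair $(X',G')$. This proves (2).\qed

\end{document}
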